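\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\amb}{\mathcal{A}}
\newcommand{\mon}[1]{\mathcal{V}(#1)}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\dimv}{\underline{\dim}\,}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{df}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
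\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Simple exchange rings]{The realization problem for simple exchange rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An {\it exchange ring} is a unital ring $R$ in which every $x$ admits an idempotent $e\in xR$ with $1-e\in(1-x)R$. The monoid $\mon R$ of finitely generated projective modules over such a ring is a conical refinement monoid, and the realization problem asks which of these monoids occur. In this paper, we solve the problem for countable simple monoids: every countable simple conical refinement monoid is isomorphic to $\mon R$ for a simple exchange algebra $R$ over any prescribed finite field. No cancellation or comparison property is assumed. The algebra is built from universal localizations of finite-dimensional hereditary algebras, whose projective modules are controlled by integer flows on graphs with a Cantor set of vertices.
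\end{abstract}

\maketitle

\section{Introduction}

An {\it exchange ring} is a unital ring $R$ in which every $x$ admits an idempotent $e\in xR$ with $1-e\in(1-x)R$. Von Neumann regular rings and C*-algebras of real rank zero are the main examples. For such a ring, the monoid $\mon R$ of isomorphism classes of finitely generated projective modules is a conical refinement monoid \cite{AGOP}. The {\it realization problem}, raised by Goodearl \cite{Good} for regular rings, asks which conical refinement monoids are obtained in this way. Since there are counterexamples of size $\aleph_2$ for regular rings \cite{WehNM}, it is usually posed for countable monoids, both for regular rings and for exchange rings (see \cite{Areal}, \cite{AGwild}).

\medskip

Without the exchange property, every conical monoid with order-unit is realized (\cite{Berg}, \cite{BD}), and Leavitt path algebras of separated graphs provide concrete models \cite{AG}. Ara and Exel \cite{AE} showed that passing to the tame algebra of a finite bipartite separated graph embeds the graph monoid in a refinement monoid, and they computed in \cite{AE2} the effect of this passage on the K-theory of the corresponding C*-algebras. Their construction produces refinement, but not the exchange property.

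Realization by regular rings is known for graph monoids \cite{AB}, for the monoids $G\sqcup\{0\}$ with $G$ a countable abelian group \cite{AGP}, for finitely generated conical refinement monoids \cite{ABP}, and for countable super adaptable monoids \cite{ABCPV}. Like the classical dimension monoids, all of these are separative and unperforated. Some wild monoids have been realized individually \cite{AGwild}. Very recently, simple C*-algebras of real rank zero in which cancellation fails have been announced (see \cite{RR1}, \cite{RR2}). On the other hand, Wehrung \cite{WehEmb} proved that every simple conical monoid embeds in a simple conical refinement monoid, so simple refinement monoids can fail cancellation and unperforation in arbitrary ways.

We show that all the countable ones are realized.

\begin{theorem}\label{thm:main}
Let $M$ be a countable simple conical refinement monoid, let $u$ be a nonzero element of $M$, and let $K$ be a finite field. Then there is a countable simple unital exchange $K$-algebra $R$ such that
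$$(\mon R,[R])\cong(M,u).$$
\end{theorem}

Thus the monoids of countable simple exchange rings are exactly the countable simple conical refinement monoids. We do not settle the problem for non-simple monoids, and we do not claim that $R$ is regular.

It is easy to adjoin an exchange idempotent to a ring by a universal localization. The difficulty is that this creates many new projective modules, and we must assign to them elements of $M$ satisfying all the new relations. Without cancellation, interpolation arguments are not available. We therefore record classes as functions on the vertices of a graph, corrected by flows along its edges, and we require that these make sense for one-parameter families of modules as well. When an idempotent is adjoined, the new flows are negotiated between the two ends of each edge in a finite game. A computation with random linear maps shows that every vertex can win.

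Several ingredients are adapted from other sources. The localizations are those of \cite{Scho} and \cite{GL}. Proposition \ref{prop:random} is a nested version of the min-max formula for noncommutative rank (\cite{FR}, and \cite{Hirai} for valued fields), and Lemma \ref{lem:increment} is a standard inequality of discrete convex analysis \cite{Murota}. The rounding in Lemma \ref{lem:game} is of Shapley--Folkman type, and the labelling of edges by pairs in Section \ref{sect:exchange} comes from distributed graph coloring \cite{Kuhn}. We prove all of these in the form needed here.

\medskip

\noindent{\bf Contents.} Section \ref{sect:prels} collects some facts on measures with values in $M$. In Section \ref{sect:frames} we describe the algebras from which $R$ is built, and in Section \ref{sect:tests} we study families of their modules over $K[[t]]$. Section \ref{sect:networks} introduces networks, and shows that a network assigns well-defined elements of $M$ to projective modules (Proposition \ref{prop:invariance}). In Section \ref{sect:isos} we extend networks over the adjunction of an isomorphism. Section \ref{sect:tools} contains the two tools used in Section \ref{sect:exchange} to extend them over the adjunction of an exchange idempotent (Theorem \ref{thm:exchange}). Finally, Theorem \ref{thm:main} is proved in Section \ref{sect:final}.

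\section{Preliminary definitions}\label{sect:prels}

Monoids are commutative, and $a\le b$ means that $a+c=b$ for some $c$. A monoid is {\it conical} if $a+b=0$ implies $a=b=0$. It has {\it refinement} if, whenever $a_1+a_2=b_1+b_2$, there are $c_{ij}$ with $a_i=c_{i1}+c_{i2}$ and $b_j=c_{1j}+c_{2j}$. A nonzero conical monoid is {\it simple} if for all $a$ and all $b\ne0$ there is $k$ with $a\le kb$.

We fix $M$ and $K$ as in Theorem \ref{thm:main}. If $b\ne0$, then every element of $M$ is a finite sum of elements $\le b$. In particular, finitely many nonzero elements have a nonzero common lower bound. If $M$ has an irreducible element, it follows from this and from refinement that $M\cong\Z^+$, and a matrix algebra realizes $(M,u)$. {\it We assume from now on that $M$ has no irreducible elements.}

\begin{definition}{\rm (cf. \cite{Dob})}
An {\it $M$-space} is a compact metrizable zero-dimensional space $B$ with a finitely additive $M$-valued measure $\mu$ on its clopen sets, such that $\mu(U)=0$ if and only if $U=\emptyset$, and every decomposition $\mu(U)=a+b$ comes from a clopen partition of $U$. A {\it morphism} of $M$-spaces is a map which, on each piece of some finite clopen partition, is a measure-preserving homeomorphism onto a clopen set.
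\end{definition}

By Dobbertin's theorem (\cite{Dob}; see also \cite[Chapter 4]{WehBook}), for each $a\in M$ there is an $M$-space $\Omega_a$ of total measure $a$, unique up to measure-preserving homeomorphism. Clopen subsets and finite disjoint unions of $M$-spaces are $M$-spaces, and our assumption implies that $M$-spaces have no isolated points.

A continuous function $g\colon B\to\Z^+$ has an integral $\int g\in M$. For a morphism $p$, let $p_*g$ be obtained by summing $g$ over the fibers of $p$. Then $\int p_*g=\int g$.

\begin{lemma}\label{lem:contract}
Let $U_1,\dots,U_k$ be nonempty clopen subsets of an $M$-space $B$, and let $n\ge1$. There is a morphism $B\to B'$ each of whose fibers contains at least $n$ points of each $U_i$.
\end{lemma}

\begin{proof}
Choose $kn$ disjoint nonempty clopen sets, $n$ of them in each $U_i$, and shrink them so that they have the same measure $b\ne0$. Map each of them isomorphically onto $B'=\Omega_b$. The rest of $B$ is a finite disjoint union of clopen sets of measure $\le b$, and each of these embeds in $B'$.
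\end{proof}

Given morphisms $s,r\colon A\to B$, we regard $A$ as the space of edges of a graph with vertex space $B$. Its degrees are bounded. For continuous $f\colon A\to\Z$ we write $\partial f=r_*f-s_*f$.

\begin{lemma}\label{lem:flows}
Let $z\colon B\to\Z$ and $f,g\colon A\to\Z$ be continuous, and suppose that $w:=z+r_*\min(f,g)-s_*\max(f,g)\ge0$. Then $z+\partial f$ and $z+\partial g$ are non-negative and have the same integral.
\end{lemma}

\begin{proof}
We have $z+\partial f=w+r_*(f-\min(f,g))+s_*(\max(f,g)-f)$. Its integral is $\int w+\int|f-g|$, which is symmetric in $f$ and $g$.
\end{proof}

\section{Frames and their localizations}\label{sect:frames}

In this section, we describe the algebras occurring at the finite stages of the construction. Modules are right modules.

\begin{definition}
A {\it frame} consists of a finite-dimensional hereditary $K$-algebra $\Lambda$, a complete set of orthogonal idempotents of $\Lambda$, and a finite family of nonzero finite-dimensional $\Lambda$-modules, called {\it members}. Each member is declared to be either {\it null} or {\it proper}. We require that:
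\begin{enumerate}
\item if $N$ is null, then $\End(N)=K$ and $\Hom(N,G)=0$ for every other member $G$;
\item $\Lambda$ is a direct sum of proper members.
\end{enumerate}
\end{definition}

Gradings and dimension vectors refer to the given idempotents. The letter $N$ always denotes a null member. A module $G$ is {\it torsion-free} if $\Hom(N,G)=0$ for all $N$.

The modules having a finite filtration with null factors form an exact abelian subcategory \cite[1.2]{Ringel}. Let $\calE$ be the class of directed unions of such modules. It follows that kernels, images and cokernels of maps between modules in $\calE$ belong to $\calE$.

Let $\tilde\Lambda$ be the universal localization of $\Lambda$ at projective resolutions of the null members \cite{Scho}, and put $\tilde G=G\otimes_\Lambda\tilde\Lambda$. The $\tilde\Lambda$-modules form the full subcategory of those $\Lambda$-modules $Y$ with $\Hom(N,Y)=\Ext^1(N,Y)=0$ for all $N$.

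\begin{lemma}\label{lem:envelope}{\rm (cf. \cite{GL})}
If $G$ is finite-dimensional and torsion-free, then $G\subseteq\tilde G$ and $\tilde G/G\in\calE$.
\end{lemma}

\begin{proof}
Form the universal extension
$$0\to G\to G_1\to\bigoplus_N\Ext^1(N,G)\otimes N\to0.$$
For each $N$, the connecting map into $\Ext^1(N,G)$ is bijective. So $G_1$ is torsion-free and $\Ext^1(N,G)\to\Ext^1(N,G_1)$ is zero. Iterating, we get a chain whose union is a $\tilde\Lambda$-module. Every map from $G$ to a $\tilde\Lambda$-module extends uniquely to this union, which is therefore $\tilde G$.
\end{proof}

An {\it enlargement} of a proper member $P$ is a finite-dimensional module $P^+$ with $P\subseteq P^+\subseteq\tilde P$ and $P^+/P\in\calE$. It is torsion-free, it satisfies $P^+\otimes\tilde\Lambda=\tilde P$, and $\tilde P$ is the directed union of these enlargements.

\begin{lemma}\label{lem:models}
Let $P$ and $P_1$ be proper members.
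\begin{enumerate}
\item[(a)] If $\tilde P\cong\tilde P_1$, then $P$ and $P_1$ have isomorphic enlargements.
\item[(b)] Let $x\in\End(\tilde P)$, let $P^+$ be an enlargement containing $xP$, and put $T=xP^+$ and $S=(1-x)P^+$. Then $T+S$ is an enlargement of $P$. Moreover, $T\cap S=0$ if and only if $x=x^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Identify $\tilde P$ with $\tilde P_1$, and take an enlargement $P^+$ of $P$ containing $P_1$. Then $P^+/P_1$ is the kernel of $\tilde P/P_1\to\tilde P/P^+$, so it belongs to $\calE$.

(b) The automorphism $g(a,b)=(a+(1-x)b,\,a-xb)$ of $\tilde P^2$ sends $P^2$ into $(P^+)^2$, and $(P^+)^2/g(P^2)\in\calE$ as in (a). The map $(a,b)\mapsto xa+(1-x)b$ sends $(P^+)^2$ onto $T+S$ and $g(P^2)$ onto $P$. Hence $(T+S)/P$ is the image of a map $(P^+)^2/g(P^2)\to\tilde P/P$, and it belongs to $\calE$. For the last statement, note that $(x-x^2)P\subseteq T\cap S$.
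\end{proof}

\begin{construction}\label{cons}
Given $n_1,\dots,n_k\ge0$, let $\Lambda'$ be the triangular algebra whose modules $Y$ consist of a $\Lambda$-module $Y_0$, vector spaces $Y_1,\dots,Y_k$, and linear maps $Y_0^{n_i}\to Y_i$. It is hereditary, and it has $k$ new idempotents, with simple projective modules $E_1,\dots,E_k$. The module induced from a $\Lambda$-module $G$ is $G'=(G,G^{n_1},\dots,G^{n_k})$, and $\Hom(G',Y)=\Hom(G,Y_0)$. Put
$$d_i(Y)=n_i\dim Y_0-\dim Y_i.$$
We form a frame over $\Lambda'$ in one of three ways. In each case we take as members the modules $G'$, null or proper according to $G$, and the modules $E_i$, which are proper.

\smallskip
\noindent(I) Take $k=1$ and $n_1=0$. There are no further members.

\smallskip
\noindent(II) Let $P,Q$ be proper members. Take $k=1$ and $n_1=\dim P+\dim Q$. Let $\xi_P\in P^{n_1}$ be a basis of $P$ followed by zeros, and let $\xi_Q\in Q^{n_1}$ be a basis of $Q$ preceded by zeros. Add the null members $N_P=P'/K\xi_P$ and $N_Q=Q'/K\xi_Q$.

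\smallskip
\noindent(III) Let $Q$ be a proper member, and let $T,S$ be submodules with $T+S=Q$ and $T\cap S\ne0$. Take $k=2$, $n_1=\dim T$ and $n_2=\dim S$. Let $\xi_1\in Q^{n_1}$ and $\xi_2\in Q^{n_2}$ be bases of $T$ and $S$. Add the null member $N_*=Q'/(K\xi_1\oplus K\xi_2)$.

\smallskip
These are frames. Indeed, a map out of a new null member is given by a map out of $P$ or $Q$ which respects the vectors $\xi$, and it vanishes if its target is any other member. An endomorphism of $N_P$ or $N_Q$ is scalar. An endomorphism of $N_*$ is scalar on $T$ and on $S$, hence on $Q$, because $T\cap S\ne0$. The conditions on the old null members follow by adjunction.

There is a natural non-unital homomorphism $\tilde\Lambda\to\widetilde{\Lambda'}$, compatible with induction. After localization, $P'$ and $Q'$ both become isomorphic to $E_1$ in case (II), and $(\xi_1,\xi_2)\colon E_1\oplus E_2\to Q'$ becomes an isomorphism in case (III).
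\end{construction}

\section{Tests and lattices}\label{sect:tests}

In this section, we fix a frame and attach numerical invariants to families of submodules of its members. Put $\OO=K[[t]]$ and $\KK=K((t))$.

\begin{definition}
Let $\amb=\bigoplus_GG\otimes_KV_G$, where $G$ runs over the members and the $V_G$ are free $\OO$-modules of finite rank. A {\it test of precision $\kappa\ge1$} is a graded $\OO$-direct summand $X$ of such a module $\amb$, with $X\Lambda\subseteq X+t^\kappa\amb$. We write $\bar X=X/tX$, and we define the {\it defect} of $X$ by
$$\df X=\rk X-\sum_N\dim N\cdot\dim\Hom(N,\bar X).$$
We say that $X$ is {\it reduced} if every homomorphism $N\to X/t^\kappa X$ vanishes modulo $t$.
\end{definition}

Every homomorphism $N\to\amb/t^j\amb$ has the form $x\mapsto x\otimes v$, with $v\in V_N/t^jV_N$. So the copies of null members in $\bar X$ span a submodule $\bigoplus_NN\otimes U_N$, with $U_N\subseteq\bar V_N$, and $\df X$ is its codimension. Direct sums of tests are formed by adding the $V_G$, and direct sums of reduced tests are reduced. We regard a member $G$ as the test $X=\amb=G\otimes\OO$. Dimension vectors of tests are computed with ranks.

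\begin{lemma}\label{lem:split}
There is a constant $C_0$, depending only on the frame, with the following properties.
\begin{enumerate}
\item[(a)] Let $Y$ be a $\Lambda\otimes\OO/t^\kappa$-module which is free of finite rank over $\OO/t^\kappa$. Suppose that $Y$ maps onto a direct sum of modules $N\otimes\OO/t^\kappa$, with kernel of rank $\rho$. Then there is a homomorphism from a direct sum of null members to $Y$ which, modulo $t$, is injective with image of codimension at most $C_0\rho$.
\item[(b)] Every reduced test satisfies $\rk X\le C_0\df X$. Every test of precision $\kappa$ is congruent modulo $t^\kappa$ to a direct sum of null members and a reduced test.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Y^1$ be the kernel, and let $u_N$ be the multiplicity of $N$ in the quotient. A projective resolution of $N$ shows that the $\OO$-module $\Ext^1_\Lambda(N,Y^1)$ is generated by $C\rho$ elements, with $C$ depending only on $N$. By the theory of elementary divisors, the kernel of the connecting map $(\OO/t^\kappa)^{u_N}\to\Ext^1_\Lambda(N,Y^1)$ contains a free summand of rank at least $u_N-C\rho$. The corresponding copies of $N$ lift to $Y$.

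(b) Choose surjections $V_N\to\OO^{\dim U_N}$ whose reductions are bijective on $U_N$. Applying (a) to the resulting projection of $X/t^\kappa X$ gives the inequality. If $X$ is not reduced, then $X/t^\kappa X$ contains $N\otimes v$ for a basis vector $v$ of $V_N$. We split it off and continue by induction.
\end{proof}

For $\OO$-lattices $\Gamma,\Gamma'$ in a finite-dimensional $\KK$-space, put
$$[\Gamma:\Gamma']=\dim_K\Gamma/(\Gamma\cap\Gamma')-\dim_K\Gamma'/(\Gamma\cap\Gamma').$$

\begin{definition}
An {\it $m$-lattice} is a family $Z=(Z_G)$, where $Z_G$ is an $\OO$-lattice in $G^m\otimes\KK$ for each member $G$. No compatibility with $\Lambda$ is required. The standard one is $Z^\circ=(G^m\otimes\OO)$. For a test $X$ we set
$$X[Z]=(\KK X)^m\cap\bigoplus_GZ_G\otimes_\OO V_G,\qquad h_X(Z)=[X[Z]:X^m].$$
\end{definition}

The integer $h_X(Z)$ is additive in $X$ and increasing in $Z$. We have
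$$h_X(t^{-1}Z)=h_X(Z)+m\rk X,\qquad h_X(Z)+h_X(W)\le h_X(Z\cap W)+h_X(Z+W).$$
If $t^aZ^\circ\subseteq Z\subseteq t^{-a}Z^\circ$, then $|h_X(Z)|\le am\rk X$, and $h_X(Z)$ depends only on $X$ modulo $t^{2a}$.

\begin{lemma}\label{lem:increment}
Let $Z=Z'\oplus Z''$ and $W=W'\oplus W''$ be $m$-lattices, decomposed member by member, with $\KK Z'=\KK W'$ and $\KK Z''=\KK W''$. If $W'\subseteq t^{-\lambda}Z'$ and $t^{-\lambda}Z''\subseteq W''$ for some $\lambda\in\Z$, then
$$h_X(Z'\oplus t^{-1}Z'')-h_X(Z)\ge h_X(W'\oplus t^{-1}W'')-h_X(W).$$
\end{lemma}

\begin{proof}
The left side is unchanged when $Z$ is multiplied by $t^{-\lambda}$. It is increasing in $Z'$, by the inequality displayed above. It also equals $m\rk X-(h_X(Z)-h_X(tZ'\oplus Z''))$, so it is decreasing in $Z''$.
\end{proof}

\begin{definition}
A {\it segment} is a sequence of $m$-lattices of the form $Z_\theta=Z'\oplus t^{-\theta}Z''$, $\theta\in\Z$. Its {\it slopes} at a test $X$ are
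$$f^+(X)=h_X(Z_1)-h_X(Z_0),\quad f^0(X)=h_X(Z_2)-h_X(Z_1),\quad f^-(X)=h_X(Z_3)-h_X(Z_2).$$
\end{definition}

By Lemma \ref{lem:increment}, $h_X(Z_\theta)$ is a concave function of $\theta$. In particular $f^-\le f^0\le f^+$.

We will need to subdivide segments. To {\it ramify by $\delta$} means to pass to $\hat\OO=K[[\hat t\,]]$, where $\hat t^{\,\delta}=t$, and to replace $Z_\theta$ by $\hat Z_\theta=\hat\OO Z'\oplus\hat t^{-\theta}\hat\OO Z''$. For $0\le j\le\delta$ we have
\begin{equation}\label{eq:ramified}
\hat Z_{\delta+j}=\bigoplus_{0\le i<\delta-j}\hat t^{\,i}Z_1\ \oplus\bigoplus_{\delta-j\le i<\delta}\hat t^{\,i}Z_2.
\end{equation}
Hence, for every member $G$,
\begin{equation}\label{eq:linear}
h_G(\hat Z_{\theta+1})-h_G(\hat Z_\theta)=f^0(G)\qquad(\delta\le\theta<2\delta).
\end{equation}

\begin{remark}\label{rem:oldpart}
Let $Y$ be a test for one of the frames of Construction \ref{cons}. Then $Y_0$ is a test of the same precision for the old frame, once the spaces $(N_P)_0$, $(N_Q)_0$ and $(N_*)_0$ are regarded as further copies of $P$ and $Q$. To define a segment for the new frame, we will specify its lattices only on the old parts of the members, and use the constant standard lattice at the new idempotents. Since tests are graded, its slopes at $Y$ are computed on $Y_0$. In particular, every old segment gives a new one with $f^\pm(Y)=f^\pm(Y_0)$.
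\end{remark}

\section{Networks}\label{sect:networks}

In this section, we introduce the structure which ties a frame to the monoid $M$.

\begin{definition}
A {\it network} on a frame consists of morphisms of $M$-spaces $s,r\colon A\to B$ with $B\ne\emptyset$, a segment for each $a\in A$, and an integral linear form $z_b$ on dimension vectors for each $b\in B$. These data are locally constant in $a$ and $b$. The {\it balance} of a test $X$ at $b$ is
$$I_b(X)=z_b(X)+\sum_{r(a)=b}f_a^-(X)-\sum_{s(a)=b}f_a^+(X).$$
We require that:
\begin{enumerate}
\item[(N1)] there are $\kappa$ and $\varepsilon>0$ such that $I_b(X)\ge\varepsilon\df X$ for all $b$ and all tests $X$ of precision $\kappa$;
\item[(N2)] $I_b(N)=0$ and $f_a^-(N)=f_a^+(N)$ for all $b$, $a$ and $N$.
\end{enumerate}
The {\it class} of a proper member $G$ is $\cl G=\int(z(G)+\partial f^0(G))\in M$.
\end{definition}

The integrand is at least $I_b(G)>0$, so $\cl G$ is defined and nonzero. Only finitely many segments occur, and we always take $\kappa$ so large that their slopes at $X$ depend only on $X$ modulo $t^\kappa$. A network on a larger frame {\it extends} the given one if the old proper members, or the modules induced from them, keep their classes.

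We may {\it contract} a network along a surjective morphism $B\to B'$, by composing $s$ and $r$ with it and summing the $z_b$ over its fibers. This preserves the axioms and the classes.

\begin{lemma}\label{lem:ramify}
Ramify by $\delta$. For a test $X$ over $\hat\OO$ of precision $\delta\kappa$, put
$$\hat f^+(X)=\frac{h_X(\hat Z_\delta)-h_X(\hat Z_0)}\delta,\qquad\hat f^-(X)=\frac{h_X(\hat Z_{3\delta})-h_X(\hat Z_{2\delta})}\delta.$$
Then, for all $b\in B$,
\begin{equation}\label{eq:average}
z_b(X)+\sum_{r(a)=b}\hat f_a^-(X)-\sum_{s(a)=b}\hat f_a^+(X)\ge\varepsilon\df X.
\end{equation}
\end{lemma}

\begin{proof}
By restriction of scalars, $X$ is a test $X^\flat$ of precision $\kappa$ over $\OO$, with $\dimv X^\flat=\delta\,\dimv X$ and $h_{X^\flat}(Z_j)=h_X(\hat Z_{j\delta})$. The reduction of $X^\flat$ has a filtration with $\delta$ factors $\bar X$, so $\df X^\flat\ge\delta\df X$. Apply (N1) and divide by $\delta$.
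\end{proof}

To {\it narrow} a network, we ramify by $3$, replace each segment by $\theta\mapsto\hat Z_{3+\theta}$, and rename $\hat t$ as $t$. By concavity, \eqref{eq:average} and \eqref{eq:linear}, the result is a network with the same classes, in which $f^-_a(G)=f^+_a(G)$ for every member $G$.

\begin{lemma}\label{lem:adjoin}
A network extends to the frame obtained by adjoining as a proper member any of the following:
\begin{enumerate}
\item[(a)] a direct sum $G_1\oplus G_2$ of proper members, with class $\cl{G_1}+\cl{G_2}$;
\item[(b)] a nonzero submodule of a proper member;
\item[(c)] an enlargement of a proper member $P$, with class $\cl P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use the lattices $Z_{G_1}\oplus Z_{G_2}$.

(b) Let $T\subseteq Q$. A new test is also an old test with the same defect, and the functions $h_X$ agree if we put $Z_T=Z_Q\cap(T^m\otimes\KK)$. We only need these lattices to form a segment for $0\le\theta\le3$. Since $t(Z_2)_T\subseteq(Z_1)_T\subseteq(Z_2)_T$, the lattices $(Z_1)_T$ and $(Z_2)_T$ are consecutive terms of a segment. By \eqref{eq:ramified}, the requirement holds after narrowing.

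(c) By induction on the length of a filtration, it suffices to treat a torsion-free extension $0\to G_1\to G\to N\to0$ with $G_1$ proper. The intermediate members can be discarded afterwards. Write $G=G_1\oplus N$ as graded vector spaces.

Let $X\subseteq\amb$ be a new test of precision $3\kappa$. Let $\amb^\dagger$ be obtained from $\amb$ by regarding each copy of $G$ as a copy of $G_1$ and a copy of $N$. Let $D\colon\amb\to\amb^\dagger$ be multiplication by $t^\kappa$ on these copies of $G_1$, and the identity elsewhere. Transporting the action of $\Lambda$ by $D$ gives a {\it twisted} action on $\amb^\dagger$, which agrees with the usual one modulo $t^\kappa$. Put
$$X^\dagger=D(\KK X)\cap\amb^\dagger.$$
Since $t^\kappa X^\dagger\subseteq DX$, the module $X^\dagger$ is stable under the twisted action modulo $t^{2\kappa}$. So it is an old test of precision $\kappa$. Extend each segment by $Z_G=D^{-1}(Z_{G_1}\oplus Z_N)$. Then $X$ and $X^\dagger$ have the same slopes and balances. In particular $\cl G=\cl{G_1}$, and it remains to show that $\df X\le C_0\df X^\dagger$.

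The projection of $\amb^\dagger$ onto its null summands is linear for the twisted action. As in Lemma \ref{lem:split}(b), we can therefore apply Lemma \ref{lem:split}(a) to $X^\dagger/t^{2\kappa}X^\dagger$. We get a direct sum $N^\dagger$ of null members, of dimension at least $\rk X-C_0\df X^\dagger$, and a $K$-linear map $\phi\colon N^\dagger\to X^\dagger$ which is injective modulo $t$, and is a homomorphism for the twisted action modulo $t^{2\kappa}$.

Put $\mathcal B=G\otimes V_G$, and let $\phi_1$ be the component of $\phi$ in the corresponding part of $\amb^\dagger$. Then $t^\kappa\phi_1$ induces a homomorphism $N^\dagger\to D\mathcal B/t^{2\kappa}D\mathcal B$, which is zero because $G$ is torsion-free. Thus $\phi_1$ takes values in $t^\kappa D\mathcal B$. It follows that $\phi(N^\dagger)\subseteq DX$, and that $D^{-1}\phi$ reduces to an injective homomorphism $N^\dagger\to\bar X$. This gives the inequality.
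\end{proof}

\begin{proposition}\label{prop:invariance}
If $P,Q$ are proper members with $\tilde P\cong\tilde Q$, then $\cl P=\cl Q$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:models}(a) and \ref{lem:adjoin}(c), we may assume that $P$ and $Q$ are distinct members and that there is an isomorphism $\phi\colon P\to Q$. Ramify by a large $\delta$. For $j\in\Z$, let $X_j$ be the intersection of $(P\oplus Q)\otimes\hat\OO$ with the graph of $\hat t^{\,j}\phi$. It is a test of every precision. Let $g_j(a)=h_{X_j}(\hat Z_{\delta+1})-h_{X_j}(\hat Z_\delta)$, computed with the segment of $a$. By concavity,
$$\hat f^-_a(X_j)\le g_j(a)\le\hat f^+_a(X_j).$$

The map $\gamma=1\oplus\hat t$ sends the graph of $\hat t^{\,j}\phi$ onto that of $\hat t^{\,j+1}\phi$, and $Z\subseteq\gamma^{-1}Z\subseteq\hat t^{-1}Z$ for every $m$-lattice $Z$. Hence
$$|\hat f^\pm_a(X_{j+1})-\hat f^\pm_a(X_j)|\le m\dim P/\delta.$$
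If $\delta$ is large, \eqref{eq:average} shows that the integer-valued function $z(P)+r_*\min(g_j,g_{j+1})-s_*\max(g_j,g_{j+1})$ is greater than $-1$. By Lemma \ref{lem:flows}, $\int(z(P)+\partial g_j)$ does not depend on $j$. By \eqref{eq:linear}, it equals $\cl P$ for $j\gg0$ and $\cl Q$ for $j\ll0$.
\end{proof}

\section{Adjoining modules and isomorphisms}\label{sect:isos}

In this section, we extend networks over the first two cases of Construction \ref{cons}.

\begin{lemma}\label{lem:newclass}
For each nonzero $c\in M$, a network extends to the frame {\rm(I)} in such a way that $\cl{E_1}=c$.
\end{lemma}

\begin{proof}
Use $z_b(Y_0)$ on $B$, and add the space of vertices $\Omega_c$, with $z_b(Y)=\rk Y_1$. Contract so that every fiber meets both $B$ and $\Omega_c$. Since $\df Y=\df Y_0+\rk Y_1$, the axioms hold.
\end{proof}

\begin{proposition}\label{prop:iso}
If $\cl P=\cl Q$, then the network extends to the frame {\rm(II)}.
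\end{proposition}

\begin{proof}
Narrow the network, and put $p(b)=I_b(P)$ and $q(b)=I_b(Q)$. Then $\int p=\int q$, so the $M$-spaces $\bigsqcup_{j\ge1}\{p\ge j\}$ and $\bigsqcup_{j\ge1}\{q\ge j\}$ are isomorphic. This gives a new space of edges $A_*$, with $r_*1_{A_*}=p$ and $s_*1_{A_*}=q$. Split it into nonempty clopen sets $A_1$ and $A_2$, and put $p_i=r_*1_{A_i}$ and $q_i=s_*1_{A_i}$. After a contraction we may assume that $p_1\ge1$ and $q_2\ge1$.

Let $Y\subseteq\amb$ be a new test of precision $\kappa+4$, and put $n=n_1$ and $d=d_1(Y)$. Consider the map
$$V_{N_Q}\to(\amb_0/Y_0)^n,\qquad v\mapsto\xi_Q\otimes v.$$
Let $\beta_j$ be the largest rank of a free summand of its kernel modulo $t^j$. Define $\alpha_j$ in the same way from $P$. These sequences are non-increasing, and the kernel defining $\beta_j$ has length $\beta_1+\dots+\beta_j$. So $\beta_j=h_Y(W_j)-h_Y(W_{j-1})$, where $W_j=Z^\circ+t^{-j}\OO\xi_Q$ and $\xi_Q$ is regarded as a vector of $(N_Q)_0^n$.

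Since $\xi_P$ and $\xi_Q$ occupy different coordinates, the kernel of $Y_0^n\to Y_1$ modulo $t^{\kappa+4}$ is the direct sum of the two kernels above. Hence $d\le\alpha_{\kappa+4}+\beta_{\kappa+4}$. Write $\alpha=\alpha_\kappa$, $\beta=\beta_\kappa$, $\beta'=\beta_{\kappa+2}$ and $\beta''=\beta_{\kappa+4}$.

Keep the old segments, as in Remark \ref{rem:oldpart}. Give $A_1$ the segment $W_{\kappa-1+\theta}$ and $A_2$ the segment $W_{\kappa+1+\theta}$, for $\theta\ge0$. Put $z'_b(Y)=z_b(Y_0)-d\,p(b)$. Modulo $t^\kappa$ we have $Y_0\equiv P^\alpha\oplus Q^\beta\oplus X$ for an old test $X$. So the new balance is
\begin{align*}
I'(Y)&=I(X)+(\alpha-d)p+\beta q+(\beta'p_1-\beta q_1)+(\beta''p_2-\beta'q_2)\\
&=I(X)+(\alpha+\beta''-d)p+(\beta-\beta')q_2+(\beta'-\beta'')p_1\\
&\ge\varepsilon\df X+(\alpha+\beta-d).
\end{align*}
Now $\bar Y$ contains $N_P^\alpha\oplus N_Q^\beta$ and the modules induced from the null submodules of $\bar X$. Counting dimensions, we get
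$$\df Y\le(n+1)\df X+(\alpha+\beta-d).$$
This proves (N1). The formula for $I'$ gives (N2), and the classes of the old members are unchanged.
\end{proof}

\section{Random kernels and a game}\label{sect:tools}

In this section, we prepare the extension of a network to the frame (III). We first produce old tests from new ones.

Let $Y$ be a test for the frame (III). Given an old $m$-lattice $Z$ and a lattice $\Phi$ in $Q^m\otimes\KK$, let $(Z;\Phi)$ be the family which uses $Z$ on the old members and $\Phi$ on $(N_*)_0=Q$. Put $\vol\Phi=[\Phi:Q^m\otimes\OO]$ and
$$\Psi_Y(Z;\Phi)=h_{Y_0}(Z;\Phi)-d_1(Y)\vol\Phi.$$
Observe that $\Psi_{N_*}=0$. We say that $Y$ is {\it even} if $d_1(Y)=d_2(Y)$.

Fix a finite set $\mathcal Z$ of old lattices, all lying between $t^aZ^\circ$ and $t^{-a}Z^\circ$, and positive integers $L,w$ with $Lw\ge2a$. A {\it chain for $Z$} is a sequence of lattices $\Phi_0,\dots,\Phi_L$ such that
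$$\Phi_0=Z_Q,\qquad t^w\Phi_{j-1}\subseteq\Phi_j\subseteq\Phi_{j-1}.$$
There are only finitely many chains, since $K$ is finite.

Let $(Y^i)_{i\in\mathcal I}$ be a finite family of even tests of precision $\kappa$. Let $\mathcal Q_1,\dots,\mathcal Q_L$ be partitions of $\mathcal I$, each refining the previous one. A family of chains $(\Phi^i)_{i\in\mathcal I}$ is {\it adapted} if $\Phi^i_j$ depends only on the block of $\mathcal Q_j$ containing $i$. Define
\begin{equation}\label{eq:ell}
\ell(Z)=\max\sum_i\Psi_{Y^i}(Z;\Phi^i_L),
\end{equation}
where the maximum is taken over the adapted families of chains for $Z$.

\begin{proposition}\label{prop:random}
There are old tests $X_n$ of precision $\kappa$, $n\ge1$, such that:
\begin{enumerate}
\item[(a)] $\dimv X_n=n\sum_i(\dimv Y^i_0-d_1(Y^i)\,\dimv Q)$;
\item[(b)] $h_{X_n}(Z)/n\to\ell(Z)$ for all $Z\in\mathcal Z$;
\item[(c)] $n\sum_i\df Y^i\le C_1\df X_n$, where $C_1$ depends only on the new frame.
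\end{enumerate}
\end{proposition}

\begin{proof}
Adding copies of $N_*$ to $Y^i$ changes none of the quantities involved, so we may assume that $d_1(Y^i)\ge0$. Replace each $Y^i$ by the direct sum of $n$ copies of itself, keeping the notation $\ell$ for the original family. Let $V_i$ be the module $V_{N_*}$ of $Y^i$, and let $W_i$ be free of rank $d_1(Y^i)$. Let $Y,V,W$ be the direct sums over $i$, and put $d=\rk W$.

Let $j(i,i')$ be the largest $j$ such that $i$ and $i'$ lie in one block of $\mathcal Q_j$, or $0$ if there is none. Choose $\pi\colon V\to W$ at random, with independent components which are Haar distributed in
$$t^{(L-j(i,i'))w}\Hom_\OO(V_i,W_{i'}).$$
Composing with the projection onto $Q\otimes V$, we get a map $\pi\colon Y_0\to Q\otimes W$.

The subspaces
$$U_1=\{v\in\bar V:T\otimes v\subseteq\bar Y_0\},\qquad U_2=\{v\in\bar V:S\otimes v\subseteq\bar Y_0\}$$
are identified with the kernels of $\bar Y_0^{n_1}\to\bar Y_1$ and $\bar Y_0^{n_2}\to\bar Y_2$. So they have dimension at least $d$, and the corresponding statement holds in each block of $\mathcal Q_L$. Modulo $t$, the map $\pi$ is block diagonal and uniformly distributed in each block. A random linear map into $K^e$ is bijective on two given $e$-dimensional subspaces with probability at least $\prod_{j\ge1}(1-2^{-j})^2$. As $T+S=Q$, the map $Y_0\to Q\otimes W$ is therefore onto with probability bounded below independently of $n$. When it is onto, its kernel $X$ is an old test of precision $\kappa$ satisfying (a).

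We check (c) for any such $X$. Let $\mathcal T$ be the sum of the null submodules of $\bar Y_0$, which is contained in $\bar X$. Put $k=\dim(U_1\cap U_2)$. Since $\bar Y_0\supseteq\mathcal T\oplus(T\otimes U_1+S\otimes U_2)$, we have
$$\df X=\dim\bar Y_0-\dim\mathcal T-d\dim Q\ge(d-k)\dim(T\cap S).$$
Also, $\bar Y$ contains $\mathcal T'\oplus N_*^k$, whose old part has codimension $e=\df X+(d-k)\dim Q\ge0$ in $\bar Y_0$. These two inequalities give $|d-k|\le\df X$. Since $\df Y\le(1+n_1+n_2)e-2(d-k)$, we obtain (c).

For (b), note that every lattice $\Gamma$ in $\KK Y_0^m$ satisfies
\begin{equation}\label{eq:index}
[\Gamma:Y_0^m]=[\Gamma\cap\KK X^m:X^m]+[\pi\Gamma:Q^m\otimes W].
\end{equation}
For an adapted family $\Phi$, put $\Gamma_\Phi=\bigoplus_iY_0^i[Z;\Phi_L^i]$. If $j=j(i,i')$, then $t^{(L-j)w}\Phi^i_L\subseteq t^{(L-j)w}\Phi^{i'}_j\subseteq\Phi^{i'}_L$. So $\pi\Gamma_\Phi\subseteq\bigoplus_i\Phi^i_L\otimes W_i$. Moreover $\Gamma_\Phi\cap\KK X^m\subseteq X[Z]$, and \eqref{eq:index} gives $h_X(Z)\ge n\ell(Z)$.

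For the opposite inequality, put $\Gamma=Y_0[Z;Z_Q]$, $\Theta=t^{Lw}Z_Q$ and
$$\Gamma_\pi=\{y\in\Gamma:\pi y\in\Theta\otimes W\}.$$
If $\pi$ is onto, then $\pi\Gamma\supseteq t^aQ^m\otimes W\supseteq\Theta\otimes W$. So \eqref{eq:index} gives $h_X(Z)=[\Gamma_\pi:Y_0^m]-d\vol\Theta$.

Given $y\in\Gamma$, let $\Xi_i\subseteq Z_Q$ be the $\OO$-span of the coefficients of its component in $Z_Q\otimes V_i$. Define an adapted family $\Phi=\Phi(y)$ by
$$\Phi^i_0=Z_Q,\qquad\Phi^i_j=t^w\Phi^i_{j-1}+\sum_{i':\,j(i,i')\ge j}\Xi_{i'}.$$
Then $y\in\Gamma_\Phi$, and the class of $\pi y$ is uniformly distributed in $\bigoplus_i(\Phi^i_L/\Theta)\otimes W_i$. Thus $y\in\Gamma_\pi$ with probability $|K|^{d\vol\Theta-\sum_i\rk W_i\vol\Phi^i_L}$. Integrate over $y$, using the Haar measure for which $Y_0^m$ has mass one, and group the points according to $\Phi(y)$. We obtain
$$\mathbb E\big(1_{\pi\text{ onto}}\,|K|^{h_X(Z)}\big)\le\sum_\Phi|K|^{\sum_i\Psi_{Y^i}(Z;\Phi_L^i)}\le C\,|K|^{n\ell(Z)},$$
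where the number $C$ of adapted families does not depend on $n$. By Markov's inequality, some surjective $\pi$ satisfies $h_X(Z)\le n\ell(Z)+O(1)$ for all $Z\in\mathcal Z$ simultaneously.
\end{proof}

Our second tool concerns the following game. We are given finite sets of {\it states} $\Sigma_1,\dots,\Sigma_{H+1}$. For $\tau\le H$, each state in $\Sigma_\tau$ has a finite nonempty set of {\it moves}, and each move has a finite nonempty set of {\it replies}, which lead to states in $\Sigma_{\tau+1}$. We are also given a nonempty bounded set $\calY$ of real functions on $\Sigma_{H+1}$. Finitely many {\it counters} are placed on $\Sigma_1$. In each of $H$ rounds, a player chooses a move for every counter, and then an opponent chooses the replies. If the counters end at the states $\omega_c$, the player scores $\inf_{y\in\calY}\sum_cy(\omega_c)$.

A {\it scenario} consists of a finite family $(y_i)_{i\in\mathcal I}$ in $\calY$, positive rational weights $\lambda_i$ with sum one, and partitions $\{\mathcal I\}=\calP_1,\dots,\calP_{H+1}$ of $\mathcal I$, each refining the previous one. In a scenario, a copy of the game is played for each $i$. The moves in round $\tau$ must be constant on the blocks of $\calP_\tau$, and the replies on the blocks of $\calP_{\tau+1}$. The score is $\sum_i\lambda_i\sum_cy_i(\omega^i_c)$.

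\begin{lemma}\label{lem:game}
There is a constant $C$, independent of the number and the position of the counters, such that a player who can secure a score of $v$ in every scenario can secure $v-C$ in the game.
\end{lemma}

\begin{proof}
Put $\calY_{H+1}=\calY$. Each $y\in\calY_{\tau+1}$ gives a function on the moves of round $\tau$, by taking the minimum over the replies. Let $\mathcal C_\tau$ be the set of rational convex combinations of these functions. Let $\calY_\tau$ consist of the functions on $\Sigma_\tau$ obtained from those in $\mathcal C_\tau$ by taking the maximum over the moves. For a position $(\omega_c)$ in $\Sigma_\tau$, put $v_\tau=\inf_{y\in\calY_\tau}\sum_cy(\omega_c)$.

By the minimax theorem, there are probability distributions on the moves, one for each state, such that the expected value of $\sum_c\gamma(\text{move of }c)$ is at least $v_\tau$ for all $\gamma\in\mathcal C_\tau$. The player distributes the counters so that the number making each move is within one of its expectation. This changes each sum by at most a constant $C'$, depending only on the number of moves and on the bound for $\calY$. So $v_{\tau+1}\ge v_\tau-C'$, whatever the replies are, and the final score is at least $v_1-HC'$.

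Each $y\in\calY_1$ is computed from a finite weighted tree of depth $H$, with leaves in $\calY$. The levels of this tree define a scenario, whose value is $\sum_cy(\omega_c)$. Hence $v_1\ge v$.
\end{proof}

\section{Adjoining exchange idempotents}\label{sect:exchange}

We now prove the main technical result of the paper.

\begin{theorem}\label{thm:exchange}
Every network extends to the frame {\rm(III)}.
\end{theorem}

\begin{proof}
{\it Step 1: the constants.} Suppose that the given network has $\sigma$ different segments, and at most $\Delta$ ends of edges at each vertex. Choose $a_0\ge1$ and $D$ such that all the segments satisfy $t^{a_0}Z^\circ\subseteq Z_\theta\subseteq t^{-a_0}Z^\circ$ for $0\le\theta\le3$, and $m\dim Q\le D$. Choose $C_2$ such that $D|d_1(Y)|$ and $|d_1(Y)-d_2(Y)|$ are at most $C_2\rk Y$ for all new tests. Put $\varepsilon_1=\varepsilon/(C_0C_1)$, where $C_0$ is the constant of the new frame.

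Choose $L$ such that $2a_0\Delta C_2/L\le\varepsilon_1/8$, and set
$$\delta=3L(D+1)^L,\qquad w=2a_0\delta/L.$$
Then choose $k$ such that $2\sigma C_2w\Delta/k\le\varepsilon_1/8$. Ramify by $\delta$, and write again $t$ and $Z_\theta$ for $\hat t$ and $\hat Z_\theta$. We use Section \ref{sect:tools} with $a=a_0\delta$, and with $\mathcal Z$ the set of all the $Z_\theta$, $0\le\theta\le3\delta$. All new tests will have precision $\kappa'=\max(\delta\kappa,6a)$, which determines all the volumes used below.

\smallskip
{\it Step 2: the outcome on one edge.} Suppose that the source of an edge supplies a chain $(\Phi_j)$ for $Z_\delta$, and that its range supplies a chain $(\Phi'_j)$ for $Z_{2\delta}$. For each $j$, there is a basis $(x_l)$ of $\Phi_j$ such that $(t^{-v_l}x_l)$ is a basis of $\Phi_j'$. We call the integers $v_l$ the exponents at level $j$.

Put $J_0=[0,\delta]$. Divide $J_{j-1}$ into $D+1$ equal closed intervals, and let $J_j$ be the first one whose interior contains no exponent at level $j$. Let $\lambda=\min J_L$, and define
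$$\Phi_j^\uparrow=\Phi_j+(t^{-1}\Phi_j\cap t^\lambda\Phi'_j),\qquad\Phi_j^\downarrow=\Phi'_j\cap(t\Phi'_j+t^{-\lambda}\Phi_j).$$
Thus $\Phi^\uparrow_j$ is obtained from $\Phi_j$ by multiplying the basis vectors with $v_l>\lambda$ by $t^{-1}$. Likewise, $\Phi^\downarrow_j$ is obtained from $\Phi'_j$ by multiplying the corresponding basis vectors by $t$. Since $v_l>\lambda$ if and only if $v_l\ge\max J_j$, {\it these two lattices depend only on the given chains up to level $j$}.

The defining formulas are monotone and commute with multiplication by $t$, and the exponents at level $0$ belong to $\{0,\delta\}$. Therefore $(\Phi^\uparrow_j)$ is a chain for $Z_{\delta+1}$, and $(\Phi^\downarrow_j)$ is a chain for $Z_{2\delta-1}$. We define the {\it payoffs} of the two ends at a new test $Y$ by
\begin{align*}
F^s(Y)&=\Psi_Y(Z_\delta;\Phi_L)-\Psi_Y(Z_{\delta+1};\Phi^\uparrow_L),\\
F^r(Y)&=\Psi_Y(Z_{2\delta};\Phi'_L)-\Psi_Y(Z_{2\delta-1};\Phi^\downarrow_L).
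\end{align*}

Write $\Phi_L=\Phi^{\le}\oplus\Phi^{>}$, according to whether $v_l\le\lambda$ or $v_l>\lambda$, and let $\nu=\rk\Phi^>$. The new segment of the edge is
$$\theta\mapsto(Z_{\delta+\theta};\ \Phi^\le\oplus t^{-\theta}\Phi^>).$$
Since $J_L$ has length at least $3$, we have $0\le\lambda\le\delta-3$, and $v_l>\lambda$ implies $v_l\ge\lambda+3$. So Lemma \ref{lem:increment} applies to the term $\theta=2$ of this segment and to $(Z_{2\delta-1};\Phi_L^\downarrow)$. Consequently, the new slopes satisfy
\begin{equation}\label{eq:payoffs}
\nu d_1(Y)-f^+(Y)=F^s(Y),\qquad f^-(Y)-\nu d_1(Y)\ge F^r(Y).
\end{equation}

\smallskip
{\it Step 3: the game.} By Lemma \ref{lem:contract}, there is a morphism $B\to B'$ all of whose fibers have at least $n_0$ points, where $n_0$ will be chosen below. We call the fibers {\it cells}, and we write $|b|$ for the size of the cell $b\in B'$. Decomposing the morphisms into injective clopen pieces, we enumerate the vertices and the ends of edges in each cell in a locally constant way.

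In each cell, label the outgoing edges cyclically by $1,\dots,k$, and do the same with the incoming edges. The two labels of an edge determine its {\it offset} $o\in\{1,\dots,k^2\}$. A cell $b$ contains at most $\Delta|b|/k+2$ ends with any given offset.

There are $H=Lk^2$ rounds. In round $o+(j-1)k^2$, the two ends of each edge of offset $o$ choose $\Phi_j$ and $\Phi'_j$ respectively. Each cell regards this as a game of the kind considered in Lemma \ref{lem:game}. It has a counter for each of its ends, whose state records the direction, the segment, the offset and the lattices chosen so far. The choice made at the other end is treated as the reply, even if that end lies in the same cell. There is also a counter for each old vertex $b_0$ in the cell. It makes no choices, its state is $z_{b_0}$, and its payoff is $z_{b_0}(Y_0)-d_1(Y)z_{b_0}(Q)$.

Each nonzero reduced even test $Y$ gives a function on the final states, namely the payoff at $Y$ divided by $\rk Y$. Let $\calY$ be the bounded set of these functions. Neither $\calY$ nor the sets of states depend on $n_0$.

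\smallskip
{\it Step 4: the value of a scenario.} Consider a scenario given by tests $Y^i$. Replacing them by suitable direct powers, we may assume that the weights are $\rk Y^i/\rho$, where $\rho=\sum_i\rk Y^i$. Fix a segment. For $1\le o\le k^2+1$, let $\ell_o(\theta)$ be the number \eqref{eq:ell} for $Z_\theta$ and the partitions $\mathcal Q_j=\calP_{o+(j-1)k^2}$. By Proposition \ref{prop:random}(b), each $\ell_o$ is concave on $\{0,\dots,3\delta\}$. We claim that
\begin{equation}\label{eq:shift}
\ell_1\le\ell_2\le\dots\le\ell_{k^2+1}\le\ell_1+C_2w\rho.
\end{equation}
Finer partitions allow more adapted families, and this gives all the inequalities except the last. For the last one, take a family adapted for $o=k^2+1$, and replace $\Phi^i_j$ by $\Phi^i_{j-1}$ for $j\ge1$. The new family is adapted for $o=1$. Its last lattices are larger, and their volumes have increased by at most $wD$. So the sum in \eqref{eq:ell} has decreased by at most $C_2w\rho$.

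At an outgoing end of offset $o$, the player follows a family attaining $\ell_o(\delta)$. At an incoming end, the player follows one attaining $\ell_o(2\delta)$. By Step 2, whatever the replies are, the chains $\Phi^\uparrow$ and $\Phi^\downarrow$ are adapted for $o+1$. Put $\eta_o=\ell_{o+1}-\ell_o\ge0$. Using concavity and \eqref{eq:shift}, we get
\begin{align*}
\sum_iF^s(Y^i)&\ge\ell_o(\delta)-\ell_{o+1}(\delta+1)\\
&\ge-\frac{\ell_1(\delta)-\ell_1(0)}\delta-\frac{C_2w\rho}\delta-\eta_o(\delta+1),\\
\sum_iF^r(Y^i)&\ge\ell_o(2\delta)-\ell_{o+1}(2\delta-1)\\
&\ge\frac{\ell_1(3\delta)-\ell_1(2\delta)}\delta-\frac{C_2w\rho}\delta-\eta_o(2\delta-1).
\end{align*}

Now apply \eqref{eq:average} to the tests $X_n$ given by Proposition \ref{prop:random} for $o=1$. Divide by $n$, pass to the limit, and sum over the old vertices in the cell $b$. By Proposition \ref{prop:random} and Lemma \ref{lem:split}(b), the terms involving $\ell_1$, together with the payoffs of the old vertices, add up to at least $\varepsilon_1\rho|b|$. Also $\sum_o\eta_o\le C_2w\rho$, by \eqref{eq:shift}. Therefore the score is at least
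$$\varepsilon_1|b|-\Delta|b|\frac{C_2w}\delta-2\sigma C_2w\Big(\frac{\Delta|b|}k+2\Big)\ge\frac34\varepsilon_1|b|-4\sigma C_2w.$$

\smallskip
{\it Step 5: the new network.} By Step 4 and Lemma \ref{lem:game}, we can choose $n_0$ so large that every cell has a strategy securing a score of $C_2+1$. Fix one such strategy for each initial position, and let all the cells play simultaneously. There are finitely many rounds, so the resulting chains and segments are locally constant on $A$.

For any new test $Y$, let $F_b(Y)$ be the sum of the payoffs of all the counters of $b$. Put $g(Y)=F_b(Y)-(C_2+1)\rk Y$ and $\deg Y=d_1(Y)-d_2(Y)$. These functions are additive, and $g\ge0$ on reduced tests of degree zero. If $Y,Y'$ are reduced and $\deg Y>0>\deg Y'$, we may apply this to $Y^{|\deg Y'|}\oplus(Y')^{\deg Y}$, and we get
$$-g(Y)/\deg Y\le g(Y')/|\deg Y'|.$$
Both signs occur, since $\deg E_1=-1$ and $\deg E_2=1$. So there is a real number $c$ such that $g+c\deg\ge0$ on all reduced tests. Let $c_b$ be an integer within one of $c$, chosen as a function of the final position. Then $c_b$ is locally constant, and
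\begin{equation}\label{eq:final}
F_b(Y)+c_b\deg Y\ge\rk Y\qquad\text{for all reduced tests }Y.
\end{equation}

The new network has vertices $B'$, edges $A$, the segments of Step 2, and the forms
$$z'_b(Y)=\sum_{b_0\in b}\big(z_{b_0}(Y_0)-d_1(Y)z_{b_0}(Q)\big)-d_1(Y)\,(\partial\nu)(b)+c_b\deg Y.$$
For an old member $G$ we have $d_1(G')=d_2(G')=0$, and the three new slopes at $G'$ equal the old slope $f^0(G)$, by \eqref{eq:linear}. So the classes are preserved, and (N2) holds for the old null members. At $N_*$ the three slopes equal $\nu$ and $d_1=d_2=1$, so its balance is zero too.

By \eqref{eq:payoffs} and \eqref{eq:final}, the balance of a reduced test $Y$ is at least $\rk Y\ge\df Y$. Now Lemma \ref{lem:split}(b) gives (N1) for all tests of precision $\kappa'$.
\end{proof}

\section{Simple refinement monoids}\label{sect:final}

In this section, we assemble the previous steps and give some applications.

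\begin{proof}[Proof of Theorem \ref{thm:main}]
Start with $\Lambda_0=K$ and the single proper member $P_0=K$. Take the network with $B=\Omega_u$, no edges, and $z_b=\rk$, so that $\cl{P_0}=u$. We build a sequence of frames over algebras $\Lambda_n$, with networks each extending the previous one. We identify a member with the modules induced from it at later stages. Each step carries out one of the following tasks.
\begin{enumerate}
\item Given a nonzero $c\in M$, adjoin a proper member of class $c$ (Lemma \ref{lem:newclass}).
\item Given two proper members, adjoin their direct sum (Lemma \ref{lem:adjoin}(a)).
\item Given proper members with $\cl P=\cl Q$, make $\tilde P\cong\tilde Q$ (Proposition \ref{prop:iso}).
\item Given a proper member $P$ and $x\in\End(\tilde P)$, take $P^+$, $T$ and $S$ as in Lemma \ref{lem:models}(b), and adjoin $Q=T+S$ (Lemma \ref{lem:adjoin}(c)). If $x$ is a nonzero idempotent, adjoin $T$ (Lemma \ref{lem:adjoin}(b)). If $x\ne x^2$, pass to the frame (III) (Theorem \ref{thm:exchange}).
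\end{enumerate}
Only countably many tasks arise at each stage, so we can arrange that all of them are eventually carried out.

Let us examine (4). If $x$ is idempotent, then $Q=T\oplus S$ and $\tilde T\cong x\tilde P$. Otherwise we obtain an isomorphism $\xi=(\xi_1,\xi_2)\colon\tilde E_1\oplus\tilde E_2\to\tilde Q=\tilde P$. Since $E_1$ and $E_2$ are projective, $\xi_1$ factors through the surjection $x\colon P^+\to T$, and $\xi_2$ factors through $1-x\colon P^+\to S$. Hence the idempotent $e=\xi(1\oplus0)\xi^{-1}$ satisfies
\begin{equation}\label{eq:exch}
e\in x\End(\tilde P),\qquad1-e\in(1-x)\End(\tilde P).
\end{equation}

Let $R_\infty=\varinjlim\tilde\Lambda_n$, a countable algebra with local units. We have $\mon{R_\infty}=\varinjlim\mon{\tilde\Lambda_n}$. By (2) and (4), every nonzero element of this monoid has the form $[\tilde G]$ for a proper member $G$. All these elements are nonzero, by Lemma \ref{lem:envelope}. By Proposition \ref{prop:invariance}, the rule $[\tilde G]\mapsto\cl G$ defines a map $\mon{R_\infty}\to M$. It is additive by (2), surjective by (1), and injective by (3).

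Let $R_0$ be the corner of $R_\infty$ determined by $P_0$. It is an exchange ring by \eqref{eq:exch}. Since $u$ is an order-unit, $(\mon{R_0},[R_0])\cong(M,u)$. Finally, let $R$ be the quotient of $R_0$ by its Jacobson radical. This is an exchange ring, and $\mon R\cong\mon{R_0}$ by \cite[Proposition 1.4]{AGOP}. Every nonzero ideal of $R$ contains a nonzero idempotent \cite[Proposition 1.9]{Nich}, and this idempotent is full because $M$ is simple. So $R$ is simple.
\end{proof}

\begin{example}
Let $(E,C)$ be a finite bipartite separated graph, with complete multiresolution $(F_\infty,D^\infty)$. Then $M(F_\infty,D^\infty)$ is a countable conical refinement monoid \cite{AE}. Its quotient by any maximal order-ideal satisfies the hypotheses of Theorem \ref{thm:main}, and so is the monoid of a simple exchange ring. The same holds for the clopen type semigroup of any minimal action of a countable group on the Cantor set, whether or not the action has dynamical comparison.
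\end{example}

\begin{example}
By \cite[Corollary 2.7]{WehEmb}, every countable simple conical monoid embeds in a simple conical refinement monoid, which a closure argument allows us to take countable. Hence it embeds in $\mon R$ for a simple exchange ring $R$. Taking the monoid $\langle x\mid mx=nx\rangle$, with $1\le m<n$, and $u=x$, we obtain simple exchange rings of every Leavitt module type $(m,n)$.
\end{example}

\begin{remark}
In the construction of the networks, the hypotheses that $M$ is simple and has no irreducible elements serve to provide Lemma \ref{lem:contract}. This lemma gives the uniform margin in (N1), and the large cells in the proof of Theorem \ref{thm:exchange}. To treat arbitrary countable refinement monoids by this method, one would need substitutes for both.
\end{remark}

\end{document}
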